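\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,times}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\FF{\mathcal F}
\def\St{\mathcal S}
\def\DD{\mathcal D}
\def\OO{\mathcal O}
\def\HH{\mathcal H}
\def\BB{\mathcal B}
\def\one{\mathbf 1}
\def\sd{\triangle}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\DeclareMathOperator{\cen}{cen}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Sharp bounds for the Gaussian noise stability deficit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By Borell's inequality, half-spaces maximize the Gaussian noise stability among sets of a given measure. We show that at correlation $\rho$ the deficit in this inequality lies between $c(1-\rho)\eta$ and $2\eta$, where $\eta$ measures how far the set is from being perfectly correlated with a half-space, and $c>0$ depends neither on the dimension, nor on $\rho$, nor on the measure of the set. We deduce a conjecture of Eldan for all measures and all correlations. We also find the optimal lower bound for the deficit in terms of the centroid of the set, including for $q$-stability.

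As a consequence, the deficit controls the square of the total-variation distance to a half-space, with no logarithmic loss and with the optimal dependence on both the correlation and the measure. The same exponent holds for two sets. The main new tool is a robust Gaussian isoperimetric inequality which is sharp uniformly in the measure.
\end{abstract}

\section{Introduction}

This paper is about sets which are nearly extremal in Borell's \emph{noise stability} inequality. Let $\gamma$ be the standard Gaussian measure on $\RR^n$ and let
$$
P_\rho f(x)=\int f\bigl(\rho x+\sqrt{1-\rho^2}\,y\bigr)\,d\gamma(y).
$$
For $0<\rho<1$ and $q>1$, the \emph{$q$-stability} of $A\subset\RR^n$ is $\St^q_\rho(A)=\int (P_{\sqrt\rho}\one_A)^q\,d\gamma$. The quantity $\St_\rho(A)=\St^2_\rho(A)$ is the probability that two $\rho$-correlated standard Gaussian vectors both fall in $A$. If $H$ is a half-space with $\gamma(H)=\gamma(A)$, then the \emph{deficit}
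$$
\DD^q_\rho(A)=\St^q_\rho(H)-\St^q_\rho(A),\qquad \DD_\rho(A)=\DD^2_\rho(A),
$$
is non-negative \cite{Bor2,IM,E}. As $\rho\to1$ this becomes the Gaussian isoperimetric inequality \cite{ST,Bor1}.

Mossel and Neeman \cite{MN} proved the first robust form of Borell's inequality. It bounds the distance to a half-space by a power of the deficit, with an exponent below $1/4$. Eldan \cite{E} introduced a distance $\eps(A)$ based on the centroid of $A$ and proved that, if $\eps(A)<e^{-1/\rho}$, then
\begin{equation}\label{eldan}
c\sqrt{1-\rho}\,\frac{\eps(A)}{|\log\eps(A)|}\le \DD_\rho(A)\le \frac{C\,\eps(A)}{\sqrt{1-\rho}},
\end{equation}
with constants depending on $\gamma(A)$. He proved the lower bound for $\DD^q_\rho$ as well, and showed that at least a factor $\sqrt{|\log\eps(A)|}$ must be lost. He then proposed another distance, $\tilde\eps_\rho(A)$, and conjectured that $\DD_\rho(A)$ lies between constant multiples of $(1-\rho)\tilde\eps_\rho(A)$ and $\tilde\eps_\rho(A)$ \cite[Conjecture 7]{E}. Heilman \cite{H} obtained such a lower bound for sets of measure $1/2$ with centroid bounded away from the origin, with $\rho^2(1-\rho^2)^2$ in place of $1-\rho$. For other measures he obtained it for a modified distance.

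More is known in the isoperimetric limit. After the dimension-dependent estimate of \cite{CFMP}, Barchiesi, Brancolini and Julin \cite{BBJ} showed that the isoperimetric deficit controls $\eps(A)$ with no logarithm. Our proofs rely on their theorem.

We have three objectives: to prove Eldan's conjecture, to prove a form of it in which the constant does not depend on $\gamma(A)$, and to find the optimal lower bound in \eqref{eldan}.

\medskip
We first fix some definitions. Let $\vp$ and $\Phi$ be the standard Gaussian density and distribution function on $\RR$. Throughout, $A$ is measurable and
$$
\gamma(A)=s=\Phi(-\alpha)\in(0,1).
$$
Let $\HH(A)$ be the family of half-spaces $\{\langle x,\theta\rangle\ge\alpha\}$ with $|\theta|=1$. Put $\cen(A)=\int_A x\,d\gamma$, and let $H(A)$ be the member of $\HH(A)$ whose normal $\theta$ points along $\cen(A)$ (any member, if $\cen(A)=0$). As in \cite{E},
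$$
\eps(A)=\vp(\alpha)^2-|\cen(A)|^2,\qquad \delta(A)=\gamma(A\sd H(A)).
$$
For $H\in\HH(A)$ define
$$
\eta_\rho(A,H)=\int(\one_H-\one_A)\,P_\rho\one_H\,d\gamma,\qquad \eta_\rho(A)=\min_{H\in\HH(A)}\eta_\rho(A,H).
$$
The number $\eta_\rho(A,H)$ is non-negative and depends only on the marginal of $A$ along the normal of $H$. Eldan's distance is $\tilde\eps_\rho(A)=\eta_\rho(A,H(A))$. Our main theorem is the following.

\begin{theorem}\label{main}
There is a universal constant $c>0$ such that for all $n$, all $A\subset\RR^n$ and all $0<\rho<1$,
\begin{equation}\label{main1}
c\,(1-\rho)\,\eta_\rho(A)\le\DD_\rho(A)\le2\,\eta_\rho(A).
\end{equation}
Moreover, with a constant $c_s>0$ depending only on $s=\gamma(A)$,
\begin{equation}\label{main2}
c_s(1-\rho)\,\tilde\eps_\rho(A)\le\DD_\rho(A)\le2\,\tilde\eps_\rho(A).
\end{equation}
\end{theorem}

Inequality \eqref{main2} is Eldan's conjecture, without its hypothesis $\eps(A)<e^{-1/\rho}$. The upper bounds are already in \cite{E}. The next theorem sharpens \eqref{eldan}, and also needs no smallness hypothesis.

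\begin{theorem}\label{cent}
For $q>1$ and $0<s<1$ there are $c_{s,q},C_{s,q}>0$ such that for all $A$ of measure $s$ and all $0<\rho<1$,
$$
c_{s,q}\,\eps(A)\min\Bigl\{\rho\sqrt{1-\rho},\ |\log\eps(A)|^{-1/2}\Bigr\}\le\DD^q_\rho(A)\le C_{s,q}\frac{\rho}{\sqrt{1-\rho}}\,\eps(A).
$$
\end{theorem}

Theorem \ref{main} comes from a geometric estimate. Let $d_H(x)$ be the distance from $x$ to $\partial H$, and for $0<\ell\le\infty$ put
$$
\Delta_\ell(A,H)=\int_{A\sd H}\min\{d_H,\ell\}\,d\gamma .
$$

\begin{theorem}\label{geom}
Let $\kappa=\sqrt{(1-\rho)/(1+\rho)}$ and $\ell=1/(\sqrt\rho+\rho|\alpha|)$. There is $H\in\HH(A)$ such that, with a universal $c>0$,
$$
\DD_\rho(A)\ge c\,\rho\sqrt{1-\rho}\,\vp(\kappa\alpha)\,\Delta_\ell(A,H).
$$
\end{theorem}

Our first corollary removes the logarithm from the total-variation bound of \cite{E}.

\begin{corollary}\label{tv}
With a universal $c>0$,
$$
\DD_\rho(A)\ge c\,\rho\sqrt{1-\rho}\;e^{\rho\alpha^2/(1+\rho)}\min_{H\in\HH(A)}\gamma(A\sd H)^2 .
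$$
Moreover, $\DD^q_\rho(A)\ge c_{s,q}\,\rho\sqrt{1-\rho}\;\delta(A)^2$ for every $q>1$.
\end{corollary}

The second gives the optimal exponent in the two-set problem studied in \cite{MN}.

\begin{corollary}\label{two}
Let $A,B\subset\RR^n$ have measures in $(0,1)$. There are $H\in\HH(A)$ and $H'\in\HH(B)$ with the same normal such that
$$
\int\one_{H'}P_\rho\one_{H}\,d\gamma-\int\one_BP_\rho\one_A\,d\gamma\ge c\,\bigl(\gamma(A\sd H)^2+\gamma(B\sd H')^2\bigr),
$$
where $c>0$ depends only on $\rho$, $\gamma(A)$ and $\gamma(B)$.
\end{corollary}

Finally, let $\OO(A)$ be the Gaussian perimeter of $A$, that is, the integral of the Gaussian density over its reduced boundary. We set $\OO(A)=\infty$ if $A$ is not of locally finite perimeter. The uniformity in $\gamma(A)$ of the results above rests on the next theorem.

\begin{theorem}\label{iso}
There is $H\in\HH(A)$ such that, with a universal constant $C$,
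$$
\Delta_{1/(1+|\alpha|)}(A,H)\le C\bigl(\OO(A)-\vp(\alpha)\bigr),\qquad
\gamma(A\sd H)^2\le C\vp(\alpha)\bigl(\OO(A)-\vp(\alpha)\bigr).
$$
\end{theorem}

The corresponding bounds of \cite{BBJ} carry an extra factor $1+\alpha^2$. They concern $H(A)$ and the untruncated quantity $\Delta_\infty$, for which that factor is necessary.

\medskip
Theorem \ref{cent} is proved in Section \ref{sec2}, Theorem \ref{iso} in Section \ref{sec3}, and the remaining results in Section \ref{sec4}. Two elementary estimates are left to the appendix.

We write $X\ls Y$ for $X\le CY$, and $X\asymp Y$ for $X\ls Y\ls X$. The constants are universal unless we say otherwise. We abbreviate $r=\sqrt\rho$, $\sigma=\sqrt{1-\rho}$ and $I=\vp\circ\Phi^{-1}$, and $\|\cdot\|_p$ is the norm of $L^p(\gamma)$. We often use that $\Phi(-x)\asymp\vp(x)/(1+x)$ for $x\ge0$. The following known results are used without proof.
\begin{itemize}
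\item \emph{Isoperimetry} \cite{ST,Bor1,BL}. One has $\vp(\alpha)\le\OO(A)\le\liminf_{h\to0}\gamma(A_h\setminus A)/h$, where $A_h$ is the $h$-neighbourhood of $A$. If a probability measure $\nu$ has a log-concave density with respect to $\gamma$, then $\Phi^{-1}(\nu(A_h))\ge\Phi^{-1}(\nu(A))+h$ and $\mathrm{Var}_\nu f\le\int|\nabla f|^2d\nu$.
\item \emph{Bobkov's inequality} \cite{Bob}. For locally Lipschitz $F:\RR^n\to[0,1]$, one has $I(\int F\,d\gamma)\le\int\BB(F)\,d\gamma$, where $\BB(F)=\sqrt{I(F)^2+|\nabla F|^2}$.
\item \emph{Hypercontractivity} \cite{Nel}. For $0<t<1$, one has $\|P_{\sqrt t}f\|_2\le\|f\|_{1+t}$.
\item \emph{The theorem of Barchiesi, Brancolini and Julin} \cite{BBJ}:
\begin{equation}\label{bbj}
\vp(\alpha)-|\cen(A)|\ls(1+\alpha^2)\bigl(\OO(A)-\vp(\alpha)\bigr).
\end{equation}
\end{itemize}

\subsection{Discussion}

The following examples show that the estimates are sharp. They are not used in the proofs.

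Let $h_j$ be the normalized Hermite polynomial of degree $j\ge2$, and let $A=\{x_1\ge\alpha'+\vartheta h_j(x_2)\}$, with $\alpha'$ chosen so that $\gamma(A)=s$. Put $m=\rho\,\vp(\alpha)\vp(\kappa\alpha)/\sqrt{1-\rho^2}$. As $\vartheta\to0$, a Taylor expansion gives
$$
\eta_\rho(A)\sim\tfrac12m\vartheta^2,\qquad \DD_\rho(A)\sim(1-\rho^{j-1})\,m\vartheta^2,\qquad \OO(A)-\vp(\alpha)\sim\tfrac{j-1}2\vp(\alpha)\vartheta^2 .
$$
So the constant $2$ in \eqref{main1} is optimal. For $j=2$ we also have $\min_H\gamma(A\sd H)\asymp\vp(\alpha)\vartheta$. Hence the lower bound in \eqref{main1}, Theorems \ref{geom} and \ref{iso}, and the first bound of Corollary \ref{tv} are optimal up to universal constants, for every $\rho$ and every $s$.

For the same set, with constants depending on $s$ and $q$, we have $\eps(A)\asymp\vartheta^2$. Then \eqref{byperim} below and the upper bound of Theorem \ref{cent} give $\DD^q_\rho(A)\ls\rho\sqrt{1-\rho}\,\eps(A)$, uniformly in $\rho$. Eldan's example $\{x_1\le-R\}\cup\{x_1\ge\alpha'\}$ has $\eps(A)\asymp R\,\Phi(-R)$ and $\DD^q_\rho(A)\ls\Phi(-R)$. Thus the lower bound of Theorem \ref{cent} is attained for every $\rho$ and every small value of $\eps(A)$.

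The constant in \eqref{main2} has to depend on $s$. Fix $\rho$ and a small $\vartheta$, and let $A=\{x_1\ge\alpha_1\}\cup\{x_2\ge\alpha_2\}$, where the first half-space has measure $(1-\vartheta)s$. Comparing with $\{x_1\ge\alpha\}$ gives $\DD_\rho(A)\le2\vartheta\,\St_\rho(H(A))$. As $s\to0$, the normal of $H(A)$ stays at a positive angle from both axes, so $\tilde\eps_\rho(A)\sim\St_\rho(H(A))$.

We do not determine the best value of $c$ in \eqref{main1}. In the limit $s\to0$, $\rho\to1$, that inequality formally becomes the dimension-free stability estimate for the logarithmic Sobolev inequality, proved in \cite{DEFFL} by a different method.

\section{Proof of Theorem \ref{cent}}\label{sec2}

We first express the deficit as the integral of a non-negative quantity along Eldan's process. We then bound this integral using \eqref{bbj}.

Let $H=\{\langle x,\theta\rangle\ge\alpha\}\in\HH(A)$ and let $\psi$ be non-decreasing. Since $\one_H-\one_A$ has mean zero,
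\begin{equation}\label{mono}
\int(\one_H-\one_A)\,\psi(\langle x,\theta\rangle)\,d\gamma=\int_{A\sd H}|\psi(\langle x,\theta\rangle)-\psi(\alpha)|\,d\gamma .
\end{equation}
In particular $\Delta_\infty(A,H)=\vp(\alpha)-\langle\cen(A),\theta\rangle$. So $|\cen(A)|\le I(\gamma(A))$, and the left side of \eqref{bbj} equals $\Delta_\infty(A,H(A))$.

\subsection{The process $v_t$}

Let $W_t$ be a standard Brownian motion in $\RR^n$ with filtration $\FF_t$. Following \cite{E}, put $S_t=\PP(W_1\in A\mid\FF_t)$, so that $\St^q_\rho(A)=\EE S_\rho^q$. For $0\le t<1$ write $\tau=1-t$ and
$$
u_t=\Phi^{-1}(S_t),\qquad v_t=\sqrt\tau\,u_t,\qquad N_t=\frac{\vp(u_t)}{\sqrt\tau},\qquad
a_t=\frac{1}{\vp(u_t)}\cen\Bigl(\frac{A-W_t}{\sqrt\tau}\Bigr).
$$
Then $|a_t|\le1$, and we put $Z_t=1-|a_t|^2$. As functions of $W_t$, the variables $S_t$ and $v_t$ have gradients $N_ta_t$ and $a_t$. Hence $v_t$ is a $1$-Lipschitz function of $W_t$, a bound due to Bakry and Ledoux \cite{BL}. Also, $N_ta_t$ is a martingale starting at $\cen(A)$. It\^o's formula gives
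$$
dv_t=\langle a_t,dW_t\rangle-\frac{v_tZ_t}{2\tau}\,dt,\qquad v_0=-\alpha .
$$
Let $U(t,v)$ solve $\partial_tU+\frac12\partial_v^2U=0$ on $[0,T]$, $T<1$, with $U,\partial_vU,\partial_v^2U$ bounded. Then
\begin{equation}\label{ito}
\EE\,U(T,v_T)=U(0,-\alpha)-\int_0^T\EE\bigl[K(t,v_t)Z_t\bigr]\frac{dt}{2\tau},\qquad K=\tau\partial_v^2U+v\partial_vU .
\end{equation}
For $U=\vp(v/\sqrt\tau)/\sqrt\tau$ we have $K=-U$, and therefore
\begin{equation}\label{perim}
\int_0^T\EE[N_tZ_t]\frac{dt}{2\tau}=\EE N_T-\vp(\alpha)\le\OO(A)-\vp(\alpha).
\end{equation}
The inequality follows by applying the isoperimetric inequality to $(A-W_T)/\sqrt{1-T}$ and taking the expectation.

For any half-space $H=\{\langle x,\theta\rangle\ge\alpha'\}$ we have $\one_{A\sd H}d_H=(\one_H-\one_A)(\langle x,\theta\rangle-\alpha')$. With $u'_t=(\langle W_t,\theta\rangle-\alpha')/\sqrt\tau$, a direct integration gives
\begin{equation}\label{local}
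\EE\bigl[(\one_{A\sd H}d_H)(W_1)\mid\FF_t\bigr]=\sqrt\tau\Bigl(\vp(u_t)\bigl(1-\langle a_t,\theta\rangle\bigr)+\int_{u_t}^{u'_t}\bigl(\Phi(z)-\Phi(u_t)\bigr)dz\Bigr).
\end{equation}
Both terms on the right are non-negative.

The next lemma takes the place of the coupling argument of \cite{E}. For $\Theta\ge1$ put $\tau_\Theta=\rho-t+\sigma^2/\Theta$ and
$$
K^\Theta_t=\frac{\sigma}{\sqrt{\Theta\tau_\Theta}}\,e^{-v_t^2/(2\tau_\Theta)},\qquad
\mathcal I_\Theta=\int_0^\rho\EE[K_t^\Theta Z_t]\frac{dt}{2\tau}.
$$

\begin{lemma}\label{formula}
One has $\DD_\rho(A)=\mathcal I_2/\pi$ and $c_q\mathcal I_{2q+2}\le\DD^q_\rho(A)\le C_q\mathcal I_1$.
\end{lemma}

\begin{proof}
Use \eqref{ito} with $T=\rho$ and $U(\rho,v)=\Phi(v/\sigma)^q$. For a half-space $Z_t=0$, so $U(0,-\alpha)=\St^q_\rho(H(A))$, and the integral in \eqref{ito} is the deficit. Differentiating shows that $K$ also solves $\partial_tK+\frac12\partial_v^2K=0$. Its terminal value is $K(\rho,\sigma u)=q(q-1)\Phi(u)^{q-2}\vp(u)^2$. This equals $e^{-u^2}/\pi$ for $q=2$, and in general it lies between $c_qe^{-(q+1)u^2}$ and $C_qe^{-u^2/2}$. The solution with terminal value $e^{-\Theta u^2/2}$, evaluated at $(t,v_t)$, is $K^\Theta_t$.
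\end{proof}

Comparing these kernels pointwise gives three consequences:
\begin{align}
\frac{\DD_{\rho'}(A)}{\sqrt{1-\rho'}}&\le\sqrt2\,\frac{\DD_\rho(A)}{\sqrt{1-\rho}}&&\text{for }\rho'\le\rho,\label{quasi}\\
\DD^q_\rho(A)&\ge c_q\sigma\,\DD_{1/2}(A)&&\text{for }\rho\ge3/4,\label{qcomp}\\
\DD^q_\rho(A)&\le C_q\sigma\bigl(\OO(A)-\vp(\alpha)\bigr).\label{byperim}
\end{align}
For \eqref{quasi}, note that $2\tau_2=1+\rho-2t$ and $1\le\frac{1+\rho-2t}{1+\rho'-2t}\le2$ when $t\le\rho'$. For \eqref{qcomp}, use $\frac34-t\le\tau_\Theta\le1$. For \eqref{byperim}, use $K^1_t=\sqrt{2\pi}\,\sigma N_t$ and \eqref{perim}.

\subsection{The proof}

In this subsection constants depend on $s$ and $q$. Let $H=H(A)$ and $\beta=\Delta_\infty(A,H)$. Then $\vp(\alpha)\beta\le\eps(A)\le\beta<1/2$.

By convexity, $\DD^q_\rho(A)\le q\int(\one_H-\one_A)P_r\bigl((P_r\one_H)^{q-1}\bigr)d\gamma$. The last factor is a non-decreasing function of $\langle x,\theta\rangle$ with Lipschitz constant $\ls\rho/\sigma$. So \eqref{mono} gives the upper bound.

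For the lower bound, assume $\beta>0$. We first show that
\begin{equation}\label{short}
\int_0^T\EE[N_tZ_t]\,dt\ge c_1T\beta\qquad\text{for all }T\le1/2 .
\end{equation}
Let $D_T=\EE N_T-\vp(\alpha)$. By \eqref{perim}, the left side is at least $D_T$. Put $u=\Phi^{-1}(P_{\sqrt T}\one_A)$ and $\tilde A=\{(x,y):y\le u(x)\}\subset\RR^{n+1}$. This set has measure $s$. Since $|\nabla u|^2\le T/(1-T)$,
$$
\OO(\tilde A)=\int\vp(u)\sqrt{1+|\nabla u|^2}\,d\gamma\le\EE N_T,\qquad
\cen(\tilde A)=\bigl(\sqrt T\cen(A),\,-\sqrt{1-T}\,\EE N_T\bigr).
$$
The second formula gives $\eps(\tilde A)\ge T\eps(A)-2D_T$. The first, with \eqref{bbj}, gives $\eps(\tilde A)\ls D_T$. This proves \eqref{short}.

Next we show that large values of $v_t$ contribute little to \eqref{short}. Let $M=\log(1/\beta)$, $f=\one_{A\sd H}d_H$ and $t\le1/2$. By \eqref{local}, $N_tZ_t\le4\,\EE[f(W_1)\mid\FF_t]$. Hypercontractivity and H\"older's inequality give, with $\vartheta=2t/(1+t)$,
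$$
\bigl(\EE[N_t^2Z_t^2]\bigr)^{1/2}\le4\|f\|_{1+t}\le4\|f\|_1^{1-\vartheta}\|f\|_2^{\vartheta}\ls\beta e^{2tM}.
$$
Since $v_t$ is a $1$-Lipschitz function of $W_t$ and $\EE\Phi(v_t/\sqrt\tau)=s$, Gaussian concentration shows that the median of $v_t$ is bounded in terms of $s$. So for $R$ large enough, $\PP(|v_t|>R/\sigma)\le2e^{-R^2/(8t\sigma^2)}$. Take
$$
T=\min\bigl\{\rho,\ 1/2,\ 1/(\sigma\sqrt M)\bigr\}.
$$
For $t\le T$ we have $2tM\le2/(t\sigma^2)$. By the Cauchy--Schwarz inequality,
$$
\EE\bigl[N_tZ_t;\,|v_t|>R/\sigma\bigr]\le C\beta\exp\Bigl(\frac{2-R^2/16}{t\sigma^2}\Bigr)\le\frac{c_1\beta}2
$$
for a suitable $R=R(s)$.

Finally let $\Theta=2q+2$. Since $\tau_\Theta\ge\tau/\Theta$ and $\tau-\tau_\Theta\le\sigma^2$, we have $K^\Theta_t\gs\sigma N_te^{-2\Theta\sigma^2v_t^2}$ for $t\le T$. On $\{|v_t|\le R/\sigma\}$ this is $\gs\sigma N_t$. Lemma \ref{formula} and \eqref{short} now give $\DD^q_\rho(A)\gs\sigma T\beta$. As $M\le|\log\eps(A)|$, the theorem follows.\qed

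\section{The isoperimetric estimate}\label{sec3}

In this section we prove Theorem \ref{iso}. Its second inequality follows from the first by the next lemma, whose proof is in the appendix.

\begin{lemma}\label{slab}
Let $H=\{x_1\ge b\}$, let $E$ be measurable and put $m=\gamma(E\sd H)$. Then $m^2\le4\Delta_1(E,H)$. If $m\ls\vp(b)/(1+|b|)$, in particular if $\gamma(E)=\gamma(H)$, then $m^2\ls\vp(b)\,\Delta_{1/(1+|b|)}(E,H)$.
\end{lemma}

Here is the plan. We smooth the set and obtain a near-extremizer of Bobkov's inequality. We show that it satisfies a Poincar\'e inequality, up to an additive error equal to the deficit. This forces its level sets to have almost the same normal, outside a set of small weight, and so singles out a half-space. We then return to the original set by \eqref{local}.

We call the set $E$ and write $\gamma(E)=s=\Phi(-b)$. Passing to the complement, we take $b\ge0$. Put
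$$
D=\OO(E)-\vp(b),\qquad \mathsf d=b^2D/\vp(b).
$$
We may assume that $b\ge b_0$ and $\mathsf d\le c_0$, where $b_0$ is a large and $c_0$ a small universal constant. Indeed, for $b\le b_0$ the theorem follows from \eqref{bbj}. For $b\ge b_0$ and $\mathsf d\ge c_0$, every $H\in\HH(E)$ satisfies $\Delta_{1/b}(E,H)\le2s/b\ls D$.

\subsection{Smoothing}

We use the process of Section \ref{sec2} for the set $E$, at a time $t\le1/100$. This time is a universal constant, fixed in Lemma \ref{poinc} before $b_0$ and $c_0$ are chosen. We regard $F=S_t$, $u=u_t$ and $a=a_t$ as functions of the standard Gaussian vector $x=W_t/\sqrt t$. Thus $F=P_{\sqrt t}\one_E=\Phi(u)$ and $\nabla u=ka$, where $k=\sqrt{t/(1-t)}$. Since $\vp(u)\le\BB(F)\le N_t=\vp(u)/\sqrt{1-t}$, formula \eqref{perim} gives
\begin{equation}\label{nearbob}
\EE\,\BB(F)\le\vp(b)+D,\qquad\EE\,\vp(u)\asymp\vp(b).
\end{equation}

\begin{lemma}\label{smooth}
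There are a smooth vector field $\tilde a$ and a function $0\le\Gamma\le2$ with $\EE[\vp(u)\Gamma]\ls D$, such that each of
$$
1-|a|^2,\qquad\bigl|1-|\tilde a|\bigr|,\qquad|a-\tilde a|^2,\qquad\|\nabla\tilde a\|_{HS}^2
$$
is at most $2\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{perim} there is $t_1\in[t/4,t/2]$ with $\EE[N_{t_1}Z_{t_1}]\le8D/t$. Put $\tilde a=\EE[a_{t_1}\mid W_t]$ and $\Gamma=1-\langle a,\tilde a\rangle$. Since $N_ta_t$ is a martingale,
$$
\EE[N_t\Gamma]=\EE N_t-\EE\bigl[N_{t_1}|a_{t_1}|^2\bigr]\le D+8D/t .
$$
The first three bounds hold because $|a|,|\tilde a|\le1$. Given $x$, the vector $W_{t_1}/\sqrt{t_1}$ is distributed as $\vartheta x+\sqrt{1-\vartheta^2}\,Y$, where $\vartheta^2=t_1/t\le1/2$ and $Y$ is standard Gaussian. Hence $\nabla\tilde a=\vartheta(1-\vartheta^2)^{-1/2}\,\EE[(a_{t_1}-a)\otimes Y\mid x]$. Bessel's inequality gives $\|\nabla\tilde a\|^2_{HS}\le\EE[|a_{t_1}-a|^2\mid x]\le2\Gamma$.
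\end{proof}

\subsection{A Poincar\'e inequality with a defect}

For exact minimizers, inequalities of this type come from the second variation, as in \cite{MR,BBJ,H}. Here $F$ is only a near-minimizer, so we use perturbations of finite size. The calculus is contained in the following fact, proved in the appendix.

\begin{fact}\label{calc}
Let $0<F<1$, $Q=F(1-F)$ and $j(\xi)=I(F+\xi Q)^2/(1+\xi(1-2F))$. Then $j(\xi)+j(-\xi)-2j(0)\le-Q^2\xi^2/3$ for $|\xi|\le1/10$.
\end{fact}

Define
$$
Q=F(1-F),\qquad\chi=\frac{1+|u|}{b+|u|},\qquad\omega=\frac{\vp(u)}{(b+|u|)^2}.
$$

\begin{lemma}\label{poinc}
If $t$ is a small enough universal constant, then every locally Lipschitz $\xi$ with $|\xi|\le2$ and $\EE[Q\chi\xi]=0$ satisfies
$$
\EE[\omega\xi^2]\ls D+\EE[\omega|\nabla\xi|^2].
$$
\end{lemma}

\begin{proof}
First let $|\xi|\le1/10$ and $\EE[Q\xi]=0$. The functions $F_\pm=F\pm Q\xi$ take values in $(0,1)$ and have mean $s$. With $\lambda_\pm=1\pm\xi(1-2F)$ we have $\nabla F_\pm=\lambda_\pm\nabla F\pm Q\nabla\xi$. Write $\BB=\BB(F)$ and add the two inequalities
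$$
\BB(F_\pm)\le\frac{\lambda_\pm\BB}2+\frac{\BB(F_\pm)^2}{2\lambda_\pm\BB}.
$$
The terms in $\langle\nabla F,\nabla\xi\rangle$ cancel. Since $\lambda_++\lambda_-=2$ and $\lambda_+^{-1}+\lambda_-^{-1}\le3$, we get
$$
\BB(F_+)+\BB(F_-)\le2\BB+\frac{j(\xi)+j(-\xi)-2j(0)+3Q^2|\nabla\xi|^2}{2\BB}.
$$
By Bobkov's inequality the left side has mean at least $2\vp(b)$. So \eqref{nearbob} and Fact \ref{calc} give
$$
\EE\Bigl[\frac{Q^2}{\BB}\xi^2\Bigr]\le12D+9\,\EE\Bigl[\frac{Q^2}{\BB}|\nabla\xi|^2\Bigr].
$$
For $\xi$ as in the statement, apply this to $\chi\xi/20$. We have $\chi^2Q^2/\BB\asymp\omega$ and $|\nabla\chi|\le k\chi$. Hence
$$
\EE[\omega\xi^2]\le C\bigl(D+\EE[\omega|\nabla\xi|^2]+k^2\EE[\omega\xi^2]\bigr),
$$
with $C$ independent of $t$. Choose $t$ so that $Ck^2\le1/2$.
\end{proof}

\subsection{Finding the half-space}

For $g\in\RR^n$, apply Lemma \ref{poinc} to $\cos(b\langle g,\tilde a\rangle)$ and $\sin(b\langle g,\tilde a\rangle)$, after subtracting suitable constants. Add the results and average over a standard Gaussian $g$. Note that $b^2\EE[\omega\Gamma]\le\EE[\vp(u)\Gamma]\ls D$. If $x,x'$ are independent with law proportional to $\omega\,d\gamma$, we obtain
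$$
\EE[\omega]\cdot\EE\Bigl[1-e^{-b^2|\tilde a(x)-\tilde a(x')|^2/2}\Bigr]\ls D .
$$
So some vector $y$ satisfies $\EE[\omega\min\{1,b^2|\tilde a-y|^2\}]\ls D$. Let $\theta$ be a unit vector with $y=|y|\theta$. Then $|\tilde a-\theta|\le2|\tilde a-y|+2\Gamma$, and therefore
\begin{equation}\label{dir}
\EE[\omega(1-\zeta_1)^2]\ls D,\qquad\text{where }\zeta_1=(1-b|\tilde a-\theta|)_+ .
\end{equation}
We rotate so that $\theta=e_1$.

For $b'\in\RR$ let $H'=\{x_1\ge b'\}$ and $u'=(\sqrt t\,x_1-b')/\sqrt{1-t}$, so that $P_{\sqrt t}\one_{H'}=\Phi(u')$. Put $w=u-u'$; then $\nabla w=k(a-\theta)$. Let $\xi$ be $\zeta_1$ times the truncation of $bw$ to $[-1,1]$. By continuity we can choose $b'$ so that $\EE[Q\chi\xi]=0$. On $\{\zeta_1>0\}$ we have $b^2|\nabla w|^2\ls b^2\Gamma+(1-\zeta_1)^2$, and so $|\nabla\xi|^2\ls b^2\Gamma+(1-\zeta_1)^2$. Lemma \ref{poinc} and \eqref{dir} give $\EE[\omega\xi^2]\ls D$. Now put
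$$
\zeta=\zeta_1\,(1-b|w|)_+ .
$$
Then $1-\zeta=1-\zeta_1+|\xi|$, and $\nabla\zeta$ obeys the same bound as $\nabla\xi$. Thus
\begin{equation}\label{zeta}
\EE\bigl[\omega\bigl((1-\zeta)^2+|\nabla\zeta|^2\bigr)\bigr]\ls D .
\end{equation}

Let $\Sigma=\{|u'|\le3b\}$. On $\Sigma\cap\{\zeta>0\}$ both $|w|$ and $|\tilde a-\theta|$ are at most $(1-\zeta)/b$, and $\vp(u')\asymp\vp(u)\asymp b^2\omega$. As $2(1-\langle a,\theta\rangle)=1-|a|^2+|a-\theta|^2$, Lemma \ref{smooth} and \eqref{zeta} yield
\begin{equation}\label{good}
\EE\bigl[\vp(u)\bigl(1-\langle a,\theta\rangle+w^2\bigr);\ \Sigma\cap\{\zeta>0\}\bigr]\ls D .
\end{equation}
Moreover, the set where $|u|>2b$ or $\zeta<1/2$ contributes at most $\vp(2b)+C\mathsf d\,\vp(b)$ to $\EE\vp(u)$. Hence
\begin{equation}\label{mass}
\EE\bigl[\vp(u);\ \Sigma\cap\{\zeta\ge1/2\}\bigr]\asymp\vp(b).
\end{equation}
The next lemma says that $\zeta$ is also close to $1$ with respect to the weight attached to $H'$.

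\begin{lemma}\label{other}
One has $|b-b'|\ls1/b$ and $\EE[\vp(u')(1-\zeta)^2;\Sigma]\ls b^2D$.
\end{lemma}

\begin{proof}
Let $M=\EE[\vp(u');\Sigma]$ and $d\nu=M^{-1}\vp(u')\one_\Sigma\,d\gamma$. This density is log-concave. By \eqref{mass} and \eqref{nearbob}, $M\,\EE_\nu\zeta^2\asymp\vp(b)$. So \eqref{zeta} gives
$$
\EE_\nu\bigl[|\nabla\zeta|^2+\zeta^2(1-\zeta)^2\bigr]\ls\mathsf d\,\EE_\nu\zeta^2 .
$$
Let $\bar\zeta=\EE_\nu\zeta$. The Poincar\'e inequality for $\nu$ gives $\mathrm{Var}_\nu\zeta\ls\mathsf d\,\EE_\nu\zeta^2$, and hence $\EE_\nu\zeta^2\le2\bar\zeta^2$. The map $z\mapsto z(1-z)$ is $1$-Lipschitz on $[0,1]$, so
$$
\bar\zeta(1-\bar\zeta)\le\|\zeta(1-\zeta)\|_{L^2(\nu)}+\|\zeta-\bar\zeta\|_{L^2(\nu)}\ls\sqrt{\mathsf d}\,\bar\zeta .
$$
Therefore $\EE_\nu(1-\zeta)^2\ls\mathsf d$ and $M\asymp\vp(b)$. This proves the second claim.

The number $\EE\vp(u')=\sqrt{1-t}\,\vp(b')$ differs from $M$ by at most $\vp(3b)$. So $\vp(b')\asymp\vp(b)$, that is, $\bigl||b'|-b\bigr|\ls1/b$. Suppose that $b'<0$. Then $\nu(u'\ge0)\ge1/2$, while $\nu(\zeta>0)\ge3/4$. On the intersection of these events $F\ge\Phi(-1)\gs\vp(u')$. Hence $s=\EE F\gs M\asymp\vp(b)$, which is false for $b\ge b_0$.
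\end{proof}

\subsection{Return to the set}

Let $H=\{x_1\ge b\}$ and $\Delta'=\Delta_{1/b}(E,H')$. We show that $\Delta'\ls D$, treating distant and nearby points separately.

\emph{Points with $d_{H'}\ge b/100$.} Let $\theta_0$ be the normal of $H(E)$. By \eqref{perim} and \eqref{bbj},
$$
\tfrac12\EE[N_t|a-\theta_0|^2]\le\EE\bigl[N_t(1-\langle a,\theta_0\rangle)\bigr]=\EE N_t-|\cen(E)|\ls b^2D .
$$
Together with \eqref{good} and \eqref{mass}, this gives $\vp(b)|\theta-\theta_0|^2\ls b^2D$. Consequently
$$
\Delta_\infty(E,H)=\vp(b)-|\cen(E)|+\tfrac12|\cen(E)|\,|\theta-\theta_0|^2\ls b^2D .
$$
The points of $E\sd H'$ with $d_{H'}\ge b/100$ lie in $E\sd H$ and have $d_H\ge b/200$. So they have measure $\ls bD$, and they contribute $\ls D$ to $\Delta'$.

\emph{Points with $d_{H'}<b/100$.} Given that $W_1$ is such a point, $u'$ is Gaussian with variance $t$ and with mean in $[-1.01b,-0.98b]$. So the event $\Sigma'=\{-2b\le u'\le-0.9b\}\subset\Sigma$ has conditional probability at least $1/2$. These points therefore contribute at most $2\,\EE[Y;\Sigma']$ to $\Delta'$, where
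$$
Y=\EE\bigl[(\one_{E\sd H'}\min\{d_{H'},1/b\})(W_1)\mid\FF_t\bigr].
$$
The part of $\Sigma'$ where $\zeta\ge1/2$ contributes $\ls D$, by \eqref{local} and \eqref{good}. Where $\zeta<1/2$ we use $Y\le(\Phi(u')+F)/b$. There $\Phi(u')/b\ls\vp(u')(1-\zeta)^2/b^2$, which contributes $\ls D$ by Lemma \ref{other}. The same bound covers $F/b$ when $u\le u'$. When $u'<u\le-b/2$ we have $F/b\ls\omega(1-\zeta)^2$, and \eqref{zeta} applies.

It remains to bound $\EE[F;\Sigma'\cap\{u>-b/2\}]$. Let $E'=E\cap\{x_1<b'-1/b\}$, so that $\gamma(E')\le\min\{s,b\Delta'\}$. On the event in question,
$$
F\le P_{\sqrt t}\one_{E'}+\Phi(u'+2/b)\le P_{\sqrt t}\one_{E'}+F/2 ,
$$
and so $F\le4(P_{\sqrt t}\one_{E'})^2/\Phi(-b/2)$. By hypercontractivity, the expectation is at most
$$
\frac{4\gamma(E')^{3/2}}{\Phi(-b/2)}\le\frac{4\sqrt s}{\Phi(-b/2)}\,b\Delta'\le\frac{b\Delta'}4
$$
for $b\ge b_0$. Altogether $\Delta'\le CD+\Delta'/2$, as required.

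Finally we replace $H'$ by $H$. Let $h=|b-b'|\ls1/b$. By Lemma \ref{slab},
$$
h\vp(b)\asymp|\gamma(E)-\gamma(H')|\le\gamma(E\sd H')\ls\sqrt{\vp(b)D}.
$$
The slab $\{d_{H'}<2h\}$ contributes $\ls h^2\vp(b)\ls D$ to $\Delta_{1/b}(E,H)$. Outside it, $E\sd H$ agrees with $E\sd H'$ and $d_H\le2d_{H'}$. Hence $\Delta_{1/b}(E,H)\ls D$, and Theorem \ref{iso} is proved.\qed

\section{The robustness estimate}\label{sec4}

The idea of this section is as follows. A small deficit forces the law of the Lipschitz function $\Phi^{-1}(P_r\one_A)$ to be nearly Gaussian on a certain range of levels. One of its level sets is then nearly isoperimetric, and Theorem \ref{iso} provides a half-space close to it. We transfer this information to $A$, which gives Theorem \ref{geom}. Theorem \ref{main} follows by expanding the quadratic form $\St_\rho$ around that half-space.

Passing to the complement, we assume $\alpha\ge0$. Put
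$$
k=r/\sigma,\qquad\Lambda=1+r\alpha,\qquad\ell=1/(r\Lambda).
$$

\subsection{A good level set}\label{level}

Write $F=P_r\one_A=\Phi(kv)$. By Section \ref{sec2}, $v$ is $1$-Lipschitz. Let $\Xi$ be the non-decreasing function which pushes the standard Gaussian measure on $\RR$ to the law of $v$. It is $1$-Lipschitz by the isoperimetric inequality. Define
$$
F_0(z)=\Phi\Bigl(\frac{rz-\alpha}\sigma\Bigr),\qquad w(z)=\Xi(z)-z+\frac\alpha r,\qquad F_*(z)=\Phi(k\Xi(z))=F_0(z+w(z)).
$$
Here $F_0(x_1)=P_r\one_{\{x_1\ge\alpha\}}(x)$, the function $F_*$ has the same law as $F$, and $w$ is non-increasing. The difference $F_0-F_*$ has mean zero and the sign of $-w$. So
$$
G(z)=\int_z^\infty(F_0-F_*)\vp\ge0,
$$
and integration by parts gives
\begin{equation}\label{green}
\DD_\rho(A)=\int(F_0^2-F_*^2)\vp=\int(F_0+F_*)'\,G\ge\int F_0'\,G .
\end{equation}
Put $L=\sigma+\sigma^2r\alpha/(1+\rho)$, $z_1=r\alpha+L/2$ and $z_2=r\alpha+L$. Define $\mu\ge0$ by
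\begin{equation}\label{mu}
\int_{z_2}^{z_2+\sigma}F_0'\,G=\mu\,\rho\,\sigma\,\vp(\alpha)\vp(\kappa\alpha).
\end{equation}

\begin{proposition}\label{core}
If $\sigma\Lambda\ge1/2$, there is $H\in\HH(A)$ with $\Delta_\ell(A,H)\ls\mu\,\vp(\alpha)$.
\end{proposition}

The proof takes up this subsection and the next. We may assume that $\Lambda^2\mu$ is smaller than a small universal constant. Indeed,
$$
\Delta_\ell(A,H(A))\le\min\{\vp(\alpha),2s\ell\}\ls\vp(\alpha)/\Lambda^2,
$$
as one sees by taking the first term if $r\alpha\le1$ and the second otherwise.

Let
$$
\Pi(z)=F_0'(z)\vp(z)=k\,\vp(\alpha)\,\vp\Bigl(\frac{z-r\alpha}\sigma\Bigr),\qquad J(z)=\int_z^\infty\Pi .
$$
Since $\sigma\Lambda\ge1/2$, we have $L\asymp\sigma^2\Lambda$ and $k\le2\Lambda$. For $z\in[z_1,z_2+\sigma]$ we have $z-r\alpha\asymp L$ and $k|rz-\alpha|/\sigma\ls\Lambda$. Hence, for such $z$ and for $|y|\le2/\Lambda$,
\begin{equation}\label{window}
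1+z\asymp\Lambda,\qquad J(z)\asymp\Pi(z)/\Lambda,\qquad F_0'(z+y)\asymp F_0'(z),\qquad\vp(z+y)\asymp\vp(z).
\end{equation}

\begin{lemma}\label{goodlevel}
There is $b\in[z_1,z_2+\sigma]$ at which $\Xi$ is differentiable and
$$
1-\Xi'(b)\ls\mu,\qquad|w(b)|\le1/\Lambda,\qquad G(b)\ls\mu\,\Pi(b).
$$
\end{lemma}

\begin{proof}
Completing the square gives
$$
F_0'(z)\Pi(z)=\frac{k^2}{\sqrt{2\pi}}\,\vp(\alpha)\vp(\kappa\alpha)\exp\Bigl(-\frac{(1+\rho)(z-z_2+\sigma)^2}{2\sigma^2}\Bigr).
$$
So $\int_{z_2}^{z_2+\sigma}F_0'J\asymp\rho\,\vp(\alpha)\vp(\kappa\alpha)/(\sigma\Lambda)$. By \eqref{mu}, there is $z_3\in[z_2,z_2+\sigma]$ with $G(z_3)\ls\mu LJ(z_3)$. Note that $\mu L$ is a small multiple of $1/\Lambda$.

Suppose that $w(z_3)<0$, and let $y=\min\{|w(z_3)|,1/\Lambda\}$. Then $w\le-y$ on $[z_3,\infty)$, so by \eqref{window}
$$
G(z_3)\ge\int_{z_3}^{z_3+1/\Lambda}\bigl(F_0(z)-F_0(z-y)\bigr)\vp(z)\,dz\gs yJ(z_3).
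$$
Thus in every case $w(z_3)\ge-C\mu L$, and the same bound holds to the left of $z_3$. For $z\in[z_1,z_3]$ it follows that
$$
G(z)\le G(z_3)+C\mu L\int_z^{z_3}\Pi\ls\mu LJ(z)\ls\mu\,\Pi(z).
$$
Similarly, if $w(z_1)>0$, then $G(z_1)=\int_{-\infty}^{z_1}(F_*-F_0)\vp\gs\min\{w(z_1),1/\Lambda\}J(z_1)$. So $w(z_1)\le C\mu L$. We conclude that $|w|\ls\mu L$ on $[z_1,z_3]$. This interval has length at least $L/2$, so it contains a point where $1-\Xi'=-w'\ls\mu$.
\end{proof}

Let $E=\{v>\Xi(b)\}$. Then $\gamma(E)=\Phi(-b)$. Since $E_h\subset\{v\ge\Xi(b)-h\}$,
$$
\OO(E)\le\vp(b)/\Xi'(b)\le(1+C\mu)\vp(b).
$$
By Theorem \ref{iso}, after a rotation the half-space $H_b=\{x_1\ge b\}$ satisfies
\begin{equation}\label{Eclose}
\Delta_{1/\Lambda}(E,H_b)\ls\mu\,\vp(b).
\end{equation}

\subsection{From the level set to the set}

\begin{lemma}\label{transfer}
One has $\int_{E\sd H_b}|F-F_*(b)|\,d\gamma\ls\mu\,\Pi(b)$.
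\end{lemma}

\begin{proof}
For $y>0$ put
$$
p_+(y)=\gamma\bigl(\{v>\Xi(b)+y\}\setminus H_b\bigr),\qquad p_-(y)=\gamma\bigl(\{v<\Xi(b)-y\}\cap H_b\bigr).
$$
With $\hat b=b+w(b)$, the integral equals
\begin{equation}\label{layer}
\int_0^\infty\bigl(p_+(y)F_0'(\hat b+y)+p_-(y)F_0'(\hat b-y)\bigr)dy .
\end{equation}

Let $y\le1/\Lambda$ and $B_y=(E\sd H_b)\cap\{d_{H_b}\ge y\}$. Consider a point counted by $p_\pm(y)$. Either it lies in $B_y$, or it is within distance $y$ of $\partial H_b$. In the second case its translate by $\mp ye_1$ lies in $B_y$, because $v$ is $1$-Lipschitz, and the translation changes the Gaussian density by a bounded factor. So $p_\pm(y)\ls\gamma(B_y)$, and \eqref{Eclose} gives
$$
\int_0^{1/\Lambda}p_\pm(y)\,dy\ls\mu\,\vp(b).
$$
By \eqref{window}, the range $y\le1/\Lambda$ contributes $\ls\mu\Pi(b)$ to \eqref{layer}. By monotonicity, we also get $p_\pm(1/\Lambda)\ls\Lambda^2\mu\,\Phi(-b)$.

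For $y\ge1/\Lambda$ we apply the isoperimetric inequality to $\gamma$ conditioned on $H_b^c$ and on $H_b$. As $v$ is $1$-Lipschitz, it shows that
$$
\Phi^{-1}\bigl(p_\pm(y)/\Phi(\pm b)\bigr)\le\Phi^{-1}\bigl(p_\pm(1/\Lambda)/\Phi(\pm b)\bigr)-(y-1/\Lambda).
$$
Since $\Phi$ is log-concave, an inequality $\Phi(z)\le\vartheta\Phi(z')$ with $\vartheta\le1$ persists when $z$ and $z'$ are decreased by the same amount. Starting from $z'=-b-2/\Lambda$ and $z'=-1/\Lambda$ respectively, we get
$$
p_+(y)\ls\Lambda^2\mu\,\Phi(-b-y-1/\Lambda),\qquad p_-(y)\ls\Lambda^2\mu\,\Phi(-b)\Phi(-y).
$$
The remaining contribution of $p_+$ to \eqref{layer} is therefore
$$
\ls\Lambda^2\mu\int_b^\infty\Phi(-z)F_0'(z)\,dz\ls\Lambda\mu J(b)\asymp\mu\,\Pi(b).
$$
For $p_-$, the bounds $b\le z_2+\sigma$ and $\hat b-b\le1/\Lambda\le2/k$ give $k(r\hat b-\alpha)/\sigma\le4k-r\alpha/2$. So
$$
F_0'(\hat b-y)\le F_0'(\hat b)\,e^{4ky-k^2y^2/2-r\alpha y/2}\ls F_0'(b)\,e^{-r\alpha y/2}.
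$$
Since $\int_0^\infty\Phi(-y)e^{-r\alpha y/2}dy\ls1/\Lambda$ and $\Phi(-b)\asymp\vp(b)/\Lambda$, this contribution is also $\ls\mu\Pi(b)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{core}}]
Let $H=\{x_1\ge\alpha\}$. Since $\gamma(E)=\gamma(H_b)$ and $\int_EF\,d\gamma=\int_b^\infty F_*\vp$, Lemmas \ref{goodlevel} and \ref{transfer} give
$$
\int_{H_b}P_r(\one_H-\one_A)\,d\gamma=G(b)+\int_{E\sd H_b}|F-F_*(b)|\,d\gamma\ls\mu\,\Pi(b).
$$
The operator $P_r$ is self-adjoint. So by \eqref{mono}, the left side equals $\int_{A\sd H}|\psi_b(x_1)-\psi_b(\alpha)|\,d\gamma$, where $\psi_b(z)=\Phi((rz-b)/\sigma)$. We have $\psi_b'(\alpha)=\Pi(b)/\vp(\alpha)$. Also $\psi_b'\asymp\psi_b'(\alpha)$ on $[\alpha-\ell,\alpha+\ell]$, because $k\ell=1/(\sigma\Lambda)\le2$ and $(b-r\alpha)/\sigma\asymp\sigma\Lambda$. Hence the left side is $\gs\Delta_\ell(A,H)\,\Pi(b)/\vp(\alpha)$.
\end{proof}

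\begin{proof}[\textbf{Proof of Theorem \ref{geom}}]
If $\sigma\Lambda\ge1/2$, combine Proposition \ref{core} with \eqref{green} and \eqref{mu}. Otherwise $\rho>3/4$, and there is $\rho'\in[3/4,\rho)$ whose parameters satisfy $\sigma'\Lambda'=1/2$. Then $\kappa'\alpha\le1$ and $\ell'\ge\ell$. By \eqref{quasi} and the case just proved, some $H\in\HH(A)$ satisfies $\DD_\rho(A)/\sigma\gs\DD_{\rho'}(A)/\sigma'\gs\Delta_\ell(A,H)$.
\end{proof}

\subsection{The quadratic term}

Let $H=\{x_1\ge\alpha\}$. Then $P_\rho\one_H=\psi(x_1)$, where $\psi(z)=\Phi((\rho z-\alpha)/\sqrt{1-\rho^2})$. Put
$$
\lambda=\psi(\alpha)=\Phi(-\kappa\alpha),\qquad\mathsf p=\psi'(\alpha)=\frac{\rho\,\vp(\kappa\alpha)}{\sqrt{1-\rho^2}}.
$$
For a set $A'$ of any measure, expanding the square gives
\begin{equation}\label{expand}
\St_\rho(A')=\St_\rho(H)+2\lambda(\gamma(A')-s)-2\int_{A'\sd H}|\psi-\lambda|\,d\gamma+\|P_r(\one_H-\one_{A'})\|_2^2 .
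\end{equation}
In particular, for every $H\in\HH(A)$,
\begin{equation}\label{ident}
2\eta_\rho(A,H)=\DD_\rho(A)+\|P_r(\one_H-\one_A)\|_2^2 .
\end{equation}

\begin{lemma}\label{quad}
For every $H\in\HH(A)$, one has $\|P_r(\one_H-\one_A)\|_2^2\ls\mathsf p\,\Delta_\ell(A,H)$.
\end{lemma}

\begin{proof}
Let $B=(A\sd H)\cap\{d_H>\ell\}$ and $m=\gamma(B)$. Then $m\le2s$ and $m\ell\le\Delta_\ell(A,H)$. Let $\mathsf S(m)$ be the noise stability of a half-space of measure $m$. Let $A_1$ agree with $H$ on $B$ and with $A$ elsewhere. By Borell's inequality, $\|P_r(\one_{A_1}-\one_A)\|_2^2\le\mathsf S(m)$.

Let $H_1=\{x_1\ge\alpha_1\}$ have the same measure as $A_1$, so that $\gamma(H\sd H_1)\le m$. Insert \eqref{expand} into the inequality $\St_\rho(A_1)\le\St_\rho(H_1)$. This gives
$$
\|P_r(\one_H-\one_{A_1})\|_2^2\le2\int_{A_1\sd H}|\psi-\lambda|\,d\gamma+\|P_r\one_{H\sd H_1}\|_2^2\ls\mathsf p\,\Delta_\ell(A,H)+\mathsf S(m).
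$$
Here we used that $\psi'(\alpha+y)\le\mathsf p\,e^{\rho\alpha|y|}\le e\,\mathsf p$ for $|y|\le\ell$. It remains to show that $\mathsf S(m)\ls\mathsf p\,\ell\,m$.

Suppose first that $r(1+\alpha)\ge1/6$. Then
$$
\frac{\mathsf p\,\ell}\lambda\asymp\frac{r+r\sigma\alpha}{\sigma+r\sigma\alpha}\gs1 .
$$
For $z\le s$ we have $\mathsf S'(z)=2\Phi(\kappa\Phi^{-1}(z))\le2\lambda$. Splitting a half-space into two parts of equal measure, and using the triangle inequality and Borell's inequality, we get $\mathsf S(m)\le4\mathsf S(m/2)\le4\lambda m$.

Suppose now that $r(1+\alpha)<1/6$. On $B$ we have $|x_1|\ge\ell-\alpha\ge2/(3r)$, so $\sqrt m\le e^{-1/(9\rho)}$. On the other hand, $\mathsf p\,\ell\asymp r\vp(\kappa\alpha)\gs re^{-1/(72\rho)}$. By hypercontractivity, $\mathsf S(m)\le m^{3/2}\ls\mathsf p\,\ell\,m$.
\end{proof}

The last lemma lets us pass from a well-chosen half-space to $H(A)$.

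\begin{lemma}\label{angle}
For every $H\in\HH(A)$, one has $\Delta_\infty(H(A),H)\le C_s\Delta_1(A,H)$.
\end{lemma}

\begin{proof}
Let $e_1$ and $\theta_0$ be the normals of $H$ and $H(A)$. The left side equals $\vp(\alpha)|\theta_0-e_1|^2/2$, so we may assume that $\Delta_1=\Delta_1(A,H)$ is small in terms of $s$. By the Cauchy--Schwarz inequality and Lemma \ref{slab}, $\Delta_\infty(A,H)\le C_s\Delta_1^{1/4}$. Hence $\langle\cen(A),e_1\rangle\ge\vp(\alpha)/2$.

Write $x=(x_1,y)$, and let $m(y)$ be the one-dimensional Gaussian measure of the fibre of $A\sd H$ over $y$. The component of $\cen(A)$ orthogonal to $e_1$ is $\int y(\one_A-\one_H)\,d\gamma$. By Bessel's inequality, its squared norm is at most $\int m(y)^2d\gamma(y)$. By Lemma \ref{slab} on each fibre, this is at most $4\Delta_1$. So $|\theta_0-e_1|^2\le C_s\Delta_1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
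The upper bounds follow from \eqref{ident}. Let $H$ be given by Theorem \ref{geom}. Since $(1-\rho)\mathsf p\le\rho\sigma\vp(\kappa\alpha)$, Lemma \ref{quad} gives
$$
(1-\rho)\|P_r(\one_H-\one_A)\|_2^2\ls\DD_\rho(A).
$$
With \eqref{ident}, this proves \eqref{main1}.

For \eqref{main2}, apply \eqref{ident} to the set $H(A)$, whose deficit is zero. As $\psi'\le\rho/\sigma$, Lemma \ref{angle} gives
$$
\|P_r(\one_H-\one_{H(A)})\|_2^2=2\eta_\rho(H(A),H)\le\frac{2\rho}\sigma\Delta_\infty(H(A),H)\le C_s\frac\rho\sigma\Delta_1(A,H).
$$
Since $\ell\ge1/(1+\alpha)$, Theorem \ref{geom} bounds the right side by $C_s\DD_\rho(A)/(1-\rho)$. By the triangle inequality, $\|P_r(\one_{H(A)}-\one_A)\|_2^2$ obeys a bound of the same form. Now use \eqref{ident} with the half-space $H(A)$.
\end{proof}

\subsection{The corollaries}

\begin{proof}[\textbf{Proof of Corollary \ref{tv}}]
The first bound follows from Theorem \ref{geom} and Lemma \ref{slab}, because $\ell\ge1/(1+\alpha)$ and $\vp(\kappa\alpha)/\vp(\alpha)=e^{\rho\alpha^2/(1+\rho)}$.

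For the second bound, let constants depend on $s$ and $q$. By Lemmas \ref{slab} and \ref{angle}, $\delta(A)^2\ls\Delta_1(A,H)$ for every $H\in\HH(A)$. So it suffices to find $H$ with $\rho\sigma\Delta_1(A,H)\ls\DD^q_\rho(A)$. For $\rho\ge3/4$, use \eqref{qcomp} and Theorem \ref{geom}.

Let $\rho\le3/4$, so that $\sigma\Lambda\ge1/2$. The deficit equals $\int(\Psi(F_0)-\Psi(F_*))\vp$. Here $\Psi(z)=z^q$, or $\Psi(z)=(1-z)^q$ if we have passed to the complement. As in \eqref{green}, it equals $\int R'G$, where
$$
R=\int_0^1\Psi'\bigl(\vartheta F_0+(1-\vartheta)F_*\bigr)\,d\vartheta
$$
is bounded and non-decreasing. On $[z_2,z_2+\sigma]$ the function $F_0$ stays away from $0$ and $1$. So the values $\vartheta\ge1/2$ give $R'\gs F_0'$ there. Thus $\mu\rho\sigma\ls\DD^q_\rho(A)$, and Proposition \ref{core} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{two}}]
Here constants depend on $\rho$, $\gamma(A)$ and $\gamma(B)$. Let $\DD$ be the left side of the inequality; it does not depend on the common normal. Define $F_0,F_*,w,G$ as in Subsection \ref{level} with $\rho^2$ in place of $\rho$, so that $F=P_\rho\one_A$. Let $z'=-\Phi^{-1}(\gamma(B))$. Since $\int_BF\,d\gamma\le\int_{z'}^\infty F_*\vp$, we have $G(z')\le\DD$.

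As in Lemma \ref{goodlevel}, $y=\min\{|w(z')|,1\}\ls G(z')$. If $w(z')\le0$, then $G\le G(z')$ to the right of $z'$, and $G\le G(z')+Cy$ to its left. If $w(z')>0$, the same holds with the sides exchanged. So $\sup G\ls\DD$, and \eqref{green} gives $\DD_{\rho^2}(A)\le2\sup G\ls\DD$. By Theorem \ref{geom}, there is $H\in\HH(A)$ with $\Delta_1(A,H)\ls\DD$.

Let $H'\in\HH(B)$ have the same normal as $H$, and put $g=\one_H-\one_A$ and $g'=\one_{H'}-\one_B$. Then
$$
\DD=\int g\,P_\rho\one_{H'}\,d\gamma+\int g'P_\rho\one_H\,d\gamma-\int P_rg\cdot P_rg'\,d\gamma .
$$
By \eqref{mono}, the first integral is non-negative and the second is $\gs\Delta_1(B,H')$. By Lemma \ref{quad}, the third is $\ls\sqrt{\Delta_1(A,H)\Delta_1(B,H')}$. Hence $\Delta_1(B,H')\ls\DD$, and Lemma \ref{slab} completes the proof.
\end{proof}

\section{Appendix}

\begin{proof}[\textbf{Proof of Lemma \ref{slab}}]
If $h\le\ell$ and $\gamma(d_H<h)\le m/2$, then $\Delta_\ell(E,H)\ge hm/2$. For the first claim take $h=m/2$. For the second, note that $\gamma(d_H<h)\ls h\vp(b)$ when $h\le1/(1+|b|)$, and take $h=cm/\vp(b)$ with $c$ small.
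\end{proof}

\begin{proof}[\textbf{Proof of Fact \ref{calc}}]
Let $p=F+\xi Q$ and $\lambda=1+\xi(1-2F)\in[0.9,1.1]$. Since $II''=-1$,
$$
j''(\xi)=\frac{2Q^2}\lambda(X^2-1),\qquad\text{where }X=I'(p)-I(p)\frac{1-2F}{Q\lambda}.
$$
We have $p(1-p)=Q(\lambda-\xi^2Q)$, and therefore
$$
\Bigl|\frac{1-2p}{p(1-p)}-\frac{1-2F}{Q\lambda}\Bigr|=\frac{|\xi^2(1-2F)-2\xi\lambda|}{\lambda(\lambda-\xi^2Q)}\le\frac14 .
$$
With $y=\Phi^{-1}(p)$,
$$
I'(p)-I(p)\frac{1-2p}{p(1-p)}=\frac{\vp(y)}{\Phi(-y)}-\Bigl(y+\frac{\vp(y)}{\Phi(y)}\Bigr).
$$
This expression is odd in $y$. For $y\le0$ its two terms are non-negative and increasing, and both equal $\sqrt{2/\pi}<0.8$ at $y=0$. So its absolute value is at most $0.8$. Since $I\le0.4$, we get $|X|\le0.9$. Hence $j''\le-Q^2/3$ on $[-1/10,1/10]$, which proves the claim.
\end{proof}

\end{document}
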